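\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{lem}{Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{pr}{Proposition}

\begin{document}

\begin{center}\textbf{Thompson's conjecture without the condition on the center\\ for simple groups of large order}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\textsl{Abstract}: Write $N(G)$ for the set of conjugacy class sizes of a finite group $G$. We prove that, for all but finitely many non-abelian finite simple groups $S$, the equality $N(G)=N(S)$ holds if and only if $G\simeq S\times A$ with $A$ abelian. Up to finitely many groups, this settles the analogue of Huppert's conjecture for class sizes, a question of A.~R.~Camina and R.~D.~Camina.

\section{Introduction}

All groups are finite, except for algebraic groups. We write $N(G)$ for the set of sizes of the conjugacy classes of $G$. Thompson conjectured that a group with trivial center and the same class sizes as a non-abelian simple group $S$ is isomorphic to $S$ (see \cite{Kour}, Question 12.38). The hypothesis on the center excludes abelian direct factors, which do not affect $N(G)$. It also excludes many other groups, and one would like to know whether abelian direct factors are the only ambiguity. For character degrees this is Huppert's conjecture. For class sizes it is the following question.
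\medskip

\textbf{Question (see \cite{CC}, Question 8)}. {\it Suppose that $S$ is a non-abelian simple group and $N(G)=N(S)$. Is $G$ isomorphic to $S\times A$ for some abelian group $A$?}
\medskip

Thompson's conjecture was proved for the non-alternating simple groups in a long series of papers, among them \cite{Vas,Ah11}, ending with \cite{GorS}. For $Alt_n$ it was proved by Gorshkov \cite{GorL,GorA} when $n$ or $n-1$ is a sum of two primes. Gorshkov and Vasil'ev \cite{GV} recently showed that $N(G)=N(S)$ together with $|G|=|S|$ implies $G\simeq S$.

Much less is known about the Question. The answer is positive for $L_2(q)$ \cite{AKLMT} and for the Suzuki groups \cite{AK}. When the prime graph of $S$ is disconnected, Ahanjideh \cite{Ah19} proved that $G/Z(G)$ has the order and the order components of $S$, and obtained a positive answer for some of these groups. However, the prime graph of a classical group is usually connected. The standard way to produce a nontrivial class of size prime to $r$ is to use the center of a Sylow $r$-subgroup, and this can fail when $Z(G)\neq1$.

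We answer the Question for all families of simple groups.

\begin{theorem}
There is a constant $C$ with the following property. If $S$ is a non-abelian simple group with $|S|>C$ and $G$ is a group with $N(G)=N(S)$, then $G\simeq S\times Z(G)$.
\end{theorem}

The following consequence is immediate.

\begin{corollary}
Let $S$ and $G$ be as in the Theorem. If $Z(G)=1$, or $G$ is perfect, or $|G|\leq|S|$, then $G\simeq S$.
\end{corollary}

The proof uses the classification of finite simple groups. It uses no known case of Thompson's conjecture and no hypothesis of Goldbach type. We have not computed $C$, and we make no claim about the finitely many simple groups of order at most $C$.

\section{Notation and preliminary results}

The $\pi$-part of an integer $a$ is $a_\pi$. Maximality in $N(G)$ refers to divisibility. The letter $c$ and the constants in $O(\cdot)$ stand for positive absolute constants. A group is \emph{large} if its order exceeds a suitable absolute constant.

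The rank of a simple group $X$ of Lie type means the rank of the ambient algebraic group, and $d_X$ is the order of the center of the simply connected version of $X$. We write $L_n^+(q)=L_n(q)$ and $L_n^-(q)$ for the linear and unitary groups, and use $D_n^\pm(q)$, $E_6^\pm(q)$ similarly. For orders, tori and automorphisms we refer to \cite{GLS,KL,SS}. We recall two facts. The centralizer in $Inndiag(X)$ of a regular unipotent element is unipotent. In a simply connected algebraic group the centralizers of semisimple elements are connected, so semisimple elements of the finite simply connected group are conjugate as soon as they are conjugate in the algebraic group.

The first lemma is standard.

\begin{lem}\label{basic}
Let $K\unlhd G$, let $x,y\in G$, and let $r$ be a prime.

(i) The product $|K:C_K(x)|\cdot|(xK)^{G/K}|$ divides $|x^G|$. Hence so does the product of the indices $|V:C_V(x)|$ over the factors $V$ of a normal series of $G$.

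(ii) If $x$ and $y$ commute and have coprime orders, then $C_G(xy)=C_G(x)\cap C_G(y)$.

(iii) Let $x$ be an $r$-element. The index of $C_G(x)K/K$ in $C_{G/K}(xK)$ is $1$ if $r\nmid|K|$, and is a power of $r$ if $K\leq Z(G)$.
\end{lem}

\begin{lem}[{\rm\cite{Cam}}]\label{cam}
If all $r'$-elements of $G$ have class size prime to $r$, then a Sylow $r$-subgroup of $G$ is a direct factor.
\end{lem}

\begin{lem}[{\rm see \cite[Lemma 6]{GorL} and \cite{KL}}]\label{lcm}
If $X$ is a non-abelian simple group, then the least common multiple of $N(X)$ is $|X|$, and $|Out(X)|=O(\log|X|)$.
\end{lem}

Let $R_e(x)$ be the set of primes modulo which the integer $x$ has order $e$. Let $\Phi_e$ be the cyclotomic polynomial and $\varphi$ Euler's function. Recall that $\varphi(e)\geq\sqrt{e/2}$.

\begin{lem}[{\rm\cite{Zs}}]\label{zs}
Let $q\geq2$ and $e\geq3$. Then $R_e(q)\neq\varnothing$ unless $(q,e)=(2,6)$. The $R_e(q)$-part of $q^e-1$ is at least $\Phi_e(q)/e\geq q^{\varphi(e)}/4e$.
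\end{lem}

\begin{lem}\label{fg}
In a simple group of Lie type of rank $l$ over $\mathbb F_q$, other than a Suzuki or Ree group, every centralizer has order at least $cq^l/l^2$.
\end{lem}
\begin{proof}
By \cite[Theorem 1.4]{FG}, centralizers in $Inndiag(X)$ have order at least $cq^l/(1+\log_ql)$. Also $d_X\leq l+1$.
\end{proof}

\begin{lem}\label{ft}
Let $t$ be a prime and let $X$ be a simple section of $GL_D(t)$.

(i) If $X$ is of Lie type in characteristic different from $t$, then $\log|X|=O(\log^2D)$.

(ii) If $X\simeq Alt_m$ with $m\geq9$, then $D\geq m-2$.
\end{lem}
\begin{proof}
(i) By \cite{FT}, either $X$ has a nontrivial projective representation of degree at most $D$ in characteristic $t$, or $X$ embeds in $Sp_{2j}(2)$ with $2^j\leq D$. In the second case we are done. In the first, if $X$ has rank $l$ over $\mathbb F_q$, then $D\geq q^{cl}$ by \cite{LS}, while $|X|\leq q^{4l^2}$. For (ii) see \cite[Section 2]{GV}.
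\end{proof}

\begin{lem}\label{syl}
Let $X$ be a large simple group of Lie type in characteristic $p$, and let $t\neq p$ be a prime. Then $|X|_t\leq|X|_p^{3/4}$, unless $X=L_2(q)$, in which case $|X|_t\leq q+1$.
\end{lem}
\begin{proof}
Let $l\geq2$ be the rank, and write $|X|_p=Q^N$, where $N\geq l(l+1)/2$ is the number of positive roots. Then $Q\geq\sqrt2$. A Sylow $t$-subgroup normalizes a maximal torus \cite[II.5.19]{SS}, and the $t$-part of the order of the Weyl group is at most $4^l$. Hence $|X|_t\leq4^l(Q+1)^l\leq(7Q)^l$, which is at most $Q^{3N/4}$ when $l$ or $Q$ is large. The case $l=1$ is clear.
\end{proof}

\section{Proof of Theorem}

From now on $S$ is a large non-abelian simple group, $N(G)=N(S)$, $Z=Z(G)$ and $\lambda=\log|S|$. Lemmas \ref{basic}(i) and \ref{lcm} give the following.

\begin{lem}\label{order}
The order of $S$ divides $|G/Z|$. If a normal subgroup of a quotient of $G$ is a direct product of non-abelian simple groups, then its order divides $|S|$.
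\end{lem}

Call a nonempty set $\pi$ of odd prime divisors of $|S|$ \emph{rigid} if
\begin{enumerate}
\item[(a)] $S$ has a cyclic Hall $\pi$-subgroup $U$, and $C_S(u)=C_S(U)$ for $1\neq u\in U$;
\item[(b)] $N(S)$ has maximal elements $\alpha$ and $\beta$ such that $\alpha$ is a $\pi'$-number and no $\pi'$-number in $N(S)\setminus\{1\}$ divides $\beta$.
\end{enumerate}
For such a set put $k=|U|$ and $\mu=\max\{|x^{N_S(U)}|: x\in C_S(U)\}$. In the next three lemmas $\pi$ is rigid, $r\in\pi$ and $R\in Syl_r(G)$.

\begin{lem}\label{cong}
Every member of $N(G)$ either is divisible by $k$, or is a $\pi'$-number congruent modulo $k$ to one of $1,\dots,\mu$.
\end{lem}
\begin{proof}
Let $x\in S$ and $k\nmid|x^S|$. By (a) we may assume that $x\in C_S(U)$, so $|x^S|$ is a $\pi'$-number. The group $U$ acts semiregularly on $x^S\setminus C_S(U)$. Since $U$ is the only Hall $\pi$-subgroup of $C_S(U)$, it has the same normalizer as its Sylow $r$-subgroup. Sylow's theorem in $C_S(x)$ now gives $x^S\cap C_S(U)=x^{N_S(U)}$.
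\end{proof}

For groups with trivial center, a result similar to part (i) of the next lemma was obtained under different hypotheses in \cite{GorO}.

\begin{lem}\label{cent}
Let $u$ be a noncentral $r$-element of $G$.

(i) $|G/Z|_\pi=k$.

(ii) Every element of $C_G(u)$ has $\pi'$-class size in $G$.

(iii) For every $s\in\pi$, a Sylow $s$-subgroup of $C_G(u)$ is a direct factor of $C_G(u)$ and a Sylow subgroup of $G$.

(iv) If $Z\leq W\unlhd G$ and $r\nmid|W/Z|$, then $C_{G/W}(uW)=C_G(u)W/W$.
\end{lem}
\begin{proof}
By Lemma \ref{basic}(ii), if $x$ is an $r'$-element of maximal class size, then $C_G(x)\leq C_G(v)$ for every $r$-element $v\in C_G(x)$. The same holds if the $r$-part of $x$ is merely central.

We first show that $Z(R)\not\leq Z$. Choose $x\in C_G(R)$ with $|x^G|=\alpha$. Its $r$-part lies in $Z(R)$. If this $r$-part is central, then $R\leq C_G(x)\leq C_G(v)$ for all $v\in R$. In that case $R$ is abelian, and $R\not\leq Z$ by Lemma \ref{order}.

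Suppose that $|G/Z|_r>|S|_r$, and choose $y$ with $|y^G|=\beta$. There is a noncentral $r$-element $v$ with $C_G(y)\leq C_G(v)$. Indeed, take the $r$-part of $y$ if it is noncentral, and any noncentral $r$-element of $C_G(y)$ otherwise. Then $|v^G|$ divides $\beta$, so $|v^G|_r=|S|_r$ by (b) and Lemma \ref{cong}. For an $r'$-element $h\in C_G(v)$ we have $|(vh)^G|=|v^G|\,|h^{C_G(v)}|$, so the last factor is prime to $r$. By Lemma \ref{cam}, $C_G(v)=R_1\times H$ with $R_1$ an $r$-group and $H$ an $r'$-group. We may assume that $R_1\leq R$. An element $z\in Z(R)\setminus Z$ centralizes $v$, so it lies in $R_1$ and centralizes both $R$ and $H$. Thus $|z^G|$ is an $r'$-number dividing $|v^G|$. By Lemma \ref{cong} it is a $\pi'$-number, contrary to (b). This proves (i).

If $x\in C_G(u)$, then $r$ divides $|C_G(x)/Z|$, and (i) gives $k\nmid|x^G|$. This proves (ii). Applying (ii) to the elements $uh$, we see that every $r'$-element $h$ of $C_G(u)$ has $\pi'$-class size in $C_G(u)$. Lemma \ref{cam}, applied first to $C_G(u)$ and then to its $r'$-factor, gives (iii). Part (iv) follows from (iii) and Lemma \ref{basic}(iii).
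\end{proof}

\begin{lem}\label{normal}
Let $Z\leq W\unlhd G$ with $r\nmid|W/Z|$, and suppose that $O_r(G/W)\neq1$. Then $G=WN_G(R)$. For every $u\in R\setminus Z$, the group $C_G(u)$ is a subgroup of index at most $\mu$ in $N_G(R)$.
\end{lem}
\begin{proof}
For a noncentral $r$-element $u$ put $R_u=O_r(C_G(u))$. This is a Sylow subgroup of $G$ by Lemma \ref{cent}. Let $K/W=O_r(G/W)$, $R_0=R\cap K$ and $M=C_G(K/W)$. Every $r$-element centralizes a Sylow $r$-subgroup of $G$, so $R\leq M$.

Put $M_0=N_M(R_0)$. The Frattini argument gives $G=WN_G(R_0)$, so $M=WM_0$. Also $[R_0,M_0]\leq R_0\cap W\leq Z$. Hence for each $u\in R_0\setminus Z$ the group $M_0$ normalizes $C_G(u)$, and therefore $R_u$. As $R\leq M_0$, we get $R_u=R$ and $M_0\leq N_G(R)$. Thus $G=MN_G(R)=WN_G(R)$.

It follows that $R_0=R$, so $R_u=R$ for all $u\in R\setminus Z$. Consequently $C_G(u)\leq N_G(R)$, and distinct Sylow $r$-subgroups intersect inside $Z$. Their number is then $1$ modulo $|RZ/Z|=|S|_r$. Put $w=|N_G(R):C_G(u)|$. We obtain $w\equiv|u^G|\pmod{|S|_r}$. By Lemma \ref{cent}(iv), $w$ is the length of an orbit on the nontrivial elements of $RZ/Z$. So $w$ is the least positive residue of $|u^G|$, and $w\leq\mu$ by Lemma \ref{cong}.
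\end{proof}

We now find rigid sets. The pairs of tori used below are of the kind considered in \cite{MSW}. We write $U_i,k_i,\mu_i$ for the data attached to a rigid set $\pi_i$.

\begin{lem}\label{exist}
Let $S$ be of Lie type in characteristic $p$. One of the following holds.

(I) There are disjoint rigid sets $\pi_1,\pi_2$ with $k_1>\mu_2$ and $k_2>\mu_1$, and $1$ is the only $(\pi_1\cup\pi_2)'$-number in $N(S)$.

(II) There is a rigid set $\pi_1$ with $C_S(U_1)=U_1$ and $k_1\mu_1<|S|_{p'}$.

In both cases $\log k_i\geq c\lambda^{1/4}$. If $C_S(U_i)$ is abelian, then its index is maximal in $N(S)$.
\end{lem}
\begin{proof}
First let $S$ be $L_2(q)$, $L_3^\pm(q)$, $C_2(q)$, or an exceptional group other than $E_7(q)$. By \cite{Wil,Kon}, $S$ has a cyclic Hall subgroup $U_1$ of odd order which is a maximal torus and is the centralizer of each of its nontrivial elements. Here $k_1\geq(q-1)/2$ and $\mu_1\leq30$. The only nontrivial $\pi_1'$-class size is $\alpha=|S|/k_1$. It is maximal because $|S|\notin N(S)$. For $\beta$ take a maximal multiple of the class size of an involution. The inequalities hold because $q$ is large, so we have (II).

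For the other groups use the following table. In it $d=d_S$, $R_e=R_e(q)$, $c_i=|C_S(U_i)|$ and $w_i=|N_S(U_i):C_S(U_i)|$.

{\footnotesize
\[
\setlength{\arraycolsep}{3pt}
\begin{array}{l|cc|cc|cc}
S&\pi_1&\pi_2&dc_1&dc_2&w_1&w_2\\ \hline
L_n^\varepsilon,\ n\geq4&R_n(\varepsilon q)&R_{n-1}(\varepsilon q)&(q^n-\varepsilon^n)/(q-\varepsilon)&q^{n-1}-\varepsilon^{n-1}&n&n-1\\
B_n,C_n,\ n\geq3\text{ odd}&R_{2n}&R_n&q^n+1&q^n-1&2n&2n\\
B_n,C_n,\ n\geq4\text{ even}&R_{2n}&R_{2n-2}&q^n+1&(q^{n-1}+1)(q^3-q)&2n&2n-2\\
D_n^-,\ n\geq4&R_{2n}&R_{2n-2}&q^n+1&(q^{n-1}+1)(q-1)&n&2n-2\\
D_n^+,\ n\geq5\text{ odd}&R_n&R_{2n-2}&q^n-1&(q^{n-1}+1)(q+1)&n&2n-2\\
D_n^+,\ n\geq4\text{ even}&R_{n-1}&R_{2n-2}&(q^{n-1}-1)(q-1)&(q^{n-1}+1)(q+1)&2n-2&2n-2\\
E_7&R_{18}&R_7&(q+1)(q^6-q^3+1)&q^7-1&18&14
\end{array}
\]}

The entries and condition (a) follow from the usual description of semisimple centralizers. All the groups $C_S(U_i)$ are maximal tori, except $C_S(U_2)$ in the third row, which has a factor of type $A_1$.

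Let $l$ be the rank. Each $\pi_i$ has the form $R_e(q)$ with $e\geq\max(3,l/2)$. Since $\lambda\leq4l^2\log q$, Lemma \ref{zs} gives $\log k_i\geq c\lambda^{1/4}$. In particular, $k_i$ exceeds any fixed power of $\lambda$ when $S$ is large. If $C_S(U_i)$ is abelian, then $\mu_i\leq w_i<k_{3-i}$. In the remaining case $\mu_2\leq2nq^3$, while $k_1\geq q^{\varphi(2n)}/8n$ and $\varphi(2n)\geq\max(4,\sqrt n)$. So again $\mu_2<k_1$.

In every row, a prime $t$ dividing both $dc_1$ and $dc_2$ divides $d$, and one of these two numbers has the same $t$-part as $d$. Thus $(c_1,c_2)=1$. So no nontrivial element centralizes both a conjugate of $U_1$ and a conjugate of $U_2$.

There is $x\in C_S(U_i)$ with $|C_S(x)|\leq4q^l$: take a generator of $U_i$, multiplied by an element of order $p$ in $C_S(U_i)$ if this group is non-abelian. Let $\alpha_i=|y^S|$ be a maximal multiple of $|x^S|$ in $N(S)$. If $k_i$ divided $\alpha_i$, then $|C_S(y)|\leq4q^l/k_i$, contrary to Lemma \ref{fg}. Hence $\alpha_i$ is a $\pi_i'$-number, and (b) holds for $\pi_i$ with $\alpha=\alpha_i$ and $\beta=\alpha_{3-i}$. Finally, $y$ is conjugate into $C_S(U_i)$. If this group is abelian, it follows that $|C_S(y)|=c_i$.
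\end{proof}

A large simple group is of Lie type or alternating, so the Theorem follows from three propositions.

\begin{pr}\label{pr1}
Let $S$ be of Lie type. Then $G/Z$ is almost simple. Its socle $L$ is isomorphic to $S$, or else $\{L,S\}=\{B_n(q),C_n(q)\}$.
\end{pr}
\begin{pr}\label{pr2}
If $S$ is of Lie type, then $G\simeq S\times Z$.
\end{pr}
\begin{pr}\label{pr3}
If $S=Alt_n$, then $G\simeq S\times Z$.
\end{pr}

\section{Proof of Proposition \ref{pr1}}

Let $p$ be the characteristic of $S$. Put $\pi=\pi_1\cup\pi_2$ in case (I) of Lemma \ref{exist}, and $\pi=\pi_1$ in case (II). Define $W$ by $W/Z=O_{\pi'}(G/Z)$. Case (II) of the next lemma is contained in \cite{Ah19}; we include a short proof.

\begin{lem}\label{sep}
Let $u_i$ be a noncentral $\pi_i$-element of prime power order.

In case (I), $C_G(u_1)\cap C_G(u_2)=Z$. Hence $C_G(u_i)/Z$ is a $\pi_{3-i}'$-group and $|G/Z|\leq|S|^2$.

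In case (II), $|C_G(u_1)/Z|=k_1$ and $|G/Z|=|S|$.
\end{lem}
\begin{proof}
Case (I) follows from Lemma \ref{cent}(ii). In case (II), every noncentral element of $C_G(u_1)$ has class size $|S|/k_1$. Suppose that $y\in C_G(u_1)$ is a noncentral $t$-element with $t\notin\pi$. Then $C_G(y)=C_G(yu_1)=C_G(u_1)$. Some class size $|x^G|$ is prime to $t$ and divisible by $k_1$. To see this in $S$, use the center of a Sylow $t$-subgroup, or an involution if $t\nmid|S|$. A conjugate of $x$ centralizes $y$, and hence $u_1$, contrary to Lemma \ref{cent}(ii). So $C_G(u_1)/Z$ is a $\pi$-group, and Lemma \ref{cent}(i) completes the proof.
\end{proof}

\begin{lem}\label{almost}
The group $G/W$ is almost simple. Its socle $L=K/W$ is of Lie type, $|L|$ has a prime divisor in each $\pi_i$, and $\log|L|\geq c\lambda^{1/4}$.
\end{lem}
\begin{proof}
Let $L=K/W$ be a minimal normal subgroup of $G/W$. Its order is divisible by a prime $r$ in some $\pi_i$. Let $R\in Syl_r(G)$.

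Suppose that $L$ is abelian, so that Lemma \ref{normal} applies. In case (I), Lemma \ref{sep} gives $k_{3-i}=|G/W|_{\pi_{3-i}}\leq\mu_i$, a contradiction.

In case (II) we get $|G/W|\leq k_1\mu_1<|S|_{p'}$, so some prime $t\neq p$ divides $|W/Z|$. The nontrivial $r$-elements of $G/Z$ act on $W/Z$ without fixed points. By Thompson's theorem $W/Z$ is nilpotent, so $V=\Omega_1(Z(O_t(W/Z)))$ is a nonzero $G/W$-module. Let $x\in G$ have the class size of a regular unipotent element of $S$. As $|G/Z|=|S|$, the group $C_G(x)/Z$ is a $p$-group. We may take $x$ to be a $p$-element, and then $C_V(x)=1$ by Lemma \ref{basic}(iii). In particular $x\notin W$. By Lemmas \ref{cent}(iv) and \ref{sep}, $(RW/W)\langle xW\rangle$ is a Frobenius group whose kernel has no fixed points on $V$. Its complement must have a fixed point \cite[Theorem 15.16]{Is}, a contradiction.

Thus $L$ is non-abelian. By Lemmas \ref{cent} and \ref{sep}, in $G/W$ the centralizer of any element of prime order $s\in\pi$ has a normal, possibly trivial, Sylow $r$-subgroup. So it contains no simple factor of $L$. It follows that $L$ is simple and that $C_{G/W}(L)$ is a $\pi'$-group, hence trivial.

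Each $k_i$ therefore divides $|Aut(L)|$, while $|Out(L)|=O(\lambda)$ by Lemma \ref{order}. This gives the assertions on $|L|$, and shows that $L$ is large. Suppose that $L=Alt_m$. Then $k_1$ divides $|L|$. For $s\in\pi_1$ the centralizer of an $s$-cycle has a normal Sylow $s$-subgroup, so $s>m/2$. This centralizer also has $\pi_1'$-index, so $\pi_1=\{s\}$. Hence $k_1\leq m=O(\lambda)$, a contradiction.
\end{proof}

Let $p_0$ be the characteristic of $L$.

\begin{lem}\label{radical}
The group $W/Z$ is a $p_0$-group. If $W\neq Z$, then $G$ has a chief factor $V$ below $W$ which is a $p_0$-group and satisfies $C_G(V)\leq W$.
\end{lem}
\begin{proof}
Let $t$ be a prime divisor of $|W/Z|$, let $P\in Syl_t(W)$, and put $M=N_G(P)$. Then $G=WM$.

Suppose that $C_M(V)\not\leq W$ for every chief factor $V$ of $M$ below $P$. Then each $C_{M\cap K}(V)$ covers $L$ and contains $Z$, so it is a normal subgroup of $\pi'$-index in $M\cap K$. Hence the $\pi$-elements of $M\cap K$ centralize every $V$, and so they centralize $P$. By Lemma \ref{almost}, they include noncentral $\pi_i$-elements of prime power order for each $i$. Since $P\not\leq Z$, this contradicts Lemma \ref{sep}.

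So $C_M(V)\leq W$ for some $V$, and $L$ is a section of $GL(V)$. We have $|V|\leq|W/Z|\leq|S|^2$, so $\dim V=O(\lambda)$. If $t\neq p_0$, Lemma \ref{ft} gives $\log|L|=O(\log^2\lambda)$, contrary to Lemma \ref{almost}. Thus $W/Z$ is a $p_0$-group, and then $M=G$.
\end{proof}

Together with Lemma \ref{order}, this shows that
\begin{equation}\label{div}
|L|\text{ divides }|S|,\qquad |S|_{p_0'}\text{ divides }|Aut(L)|.
\end{equation}
We now identify $L$ by the method of Artin, as in \cite{KLST}.

\begin{lem}
We have $p_0=p$.
\end{lem}
\begin{proof}
Suppose not. Then $|L|_{p_0}\leq|S|_{p_0}$ and $|S|_p\leq|L|_p\cdot O(\log|S|_p)$ by \eqref{div}. By Lemma \ref{syl}, this is possible only if $S=L_2(q)$ and $L=L_2(q_0)$, with $q_0\geq cq/\log q$. Since $q_0$ divides $|S|$, we can write $q=jq_0+\eta$ with $\eta=\pm1$ and $1\leq j=O(\log q)$. The number $q_0-\eta$ divides $|L|$, and hence divides $q(q^2-1)$. But $q(q^2-1)\equiv\eta j(j+1)(j+2)\pmod{q_0-\eta}$. So $q_0=O(\log^3q)$, a contradiction.
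\end{proof}

\begin{lem}\label{ident}
Either $L\simeq S$ or $\{L,S\}=\{B_n(q),C_n(q)\}$.
\end{lem}
\begin{proof}
For a simple group $X$ of Lie type over the field of order $p^f$, write the order formula as
\[
d_X|X|_{p'}=\prod_{a\geq1}(p^a-1)^{\gamma_X(a)}.
\]
Explicitly, let $\delta_i$ be the indicator function of the point $if$. For untwisted $X$, the function $\gamma_X$ is the sum of the $\delta_i$ over the degrees $i$ of the Weyl group. For the twisted groups it is as follows:
\[
\begin{array}{ll}
L_n^-:&\sum_{i\text{ even}}\delta_i+\sum_{i\text{ odd}}(\delta_{2i}-\delta_i),\text{ where }2\leq i\leq n;\\
D_n^-:&\delta_2+\delta_4+\dots+\delta_{2n}-\delta_n;\\
E_6^-:&\delta_2-\delta_5+\delta_6+\delta_8-\delta_9+\delta_{10}+\delta_{12}+\delta_{18};\\
{}^3D_4:&\delta_2-\delta_4+\delta_6+\delta_{12};\qquad {}^2F_4:\ \delta_1-\delta_3+\delta_4+\delta_{12};\\
{}^2B_2:&\delta_1-\delta_2+\delta_4;\qquad {}^2G_2:\ \delta_1-\delta_3+\delta_6.
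\end{array}
\]
No two types give the same function up to rescaling of the argument, except $B_n$ and $C_n$. So we may assume that $\gamma_S\neq\gamma_L$. Let $a$ be the largest point at which they differ.

By \eqref{div}, the fraction $\theta=d_S|S|_{p'}/(d_L|L|_{p'})$ in lowest terms has numerator and denominator $O(\lambda^2)$. The $R_a(p)$-part of $p^a-1$ divides one of them. Lemma \ref{zs} yields
\begin{equation}\label{small}
a\leq2\quad\text{or}\quad a\log p=O(\log^2\lambda).
\end{equation}
Also $\log|L|\geq c\lambda$ by \eqref{div}. Hence, for each of $S$ and $L$, the rank $l$ and field order $p^f$ satisfy $l^2f\log p\geq c\lambda$.

Suppose that one of the two groups has rank greater than a suitable absolute constant $l_0$. Let $\omega\geq lf$ be the largest point in the support of its function. Then $\omega\log p\geq c\sqrt\lambda$, so $a<\omega/4$ by \eqref{small}. Thus $\gamma_S$ and $\gamma_L$ agree above $\omega/4$, and both groups are classical of large rank. On $(\omega/4,\omega]$ the functions look as follows. For $L_n$, $B_n$ and $C_n$ we have the indicator of the multiples of $f$, $2f$ and $2f$, respectively. For $D_n^\pm$ we have the indicator of the multiples of $2f$, changed by $\pm1$ at one point. For $L_n^-$ there are many negative values. Within each family the restriction determines $f$ and $n$. Hence one of our groups is $L_n(q^2)$ and the other is $B_n(q)$ or $C_n(q)$, for some $q=p^f$.

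Their $p$-parts are $q^{n^2-n}$ and $q^{n^2}$, so $L=L_n(q^2)$. Since $q^n>|Out(L)|$, we have $W\neq Z$. Take $V$ from Lemma \ref{radical}, a prime $r\in R_{2nf}(p)$, and an $r$-element $u\in K\setminus W$. Then $|V:C_V(u)|\geq q^{2n}$ and $C_L(u)$ is a $p'$-group. By Lemma \ref{basic}(i), $|u^G|_p\geq q^{n^2+n}>|S|_p$, a contradiction.

So both ranks are at most $l_0$, and $f\log p\geq c\lambda$ for both groups. Since $a$ is a multiple of one of the two values of $f$, \eqref{small} forces $a\leq2$. Then $\log p\geq c\lambda$, so both values of $f$ are bounded. Hence $d_S$, $d_L$ and $|Out(L)|$ are bounded, and $\theta$ lies in a fixed finite set. But $\theta=(p-1)^i(p+1)^j$ with $(i,j)\neq(0,0)$ and $i,j$ bounded. This is impossible for large $p$.
\end{proof}

In particular $|L|=|S|$. Suppose that $W\neq Z$, and take $V$ from Lemma \ref{radical}. By Lemma \ref{lcm} there is $x\in K$ with $|L:C_L(x)|_p=|S|_p$. Since $x$ does not centralize $V$, Lemma \ref{basic}(i) gives $|x^G|_p>|S|_p$. This contradiction shows that $W=Z$, and Proposition \ref{pr1} follows.

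\section{Proof of Proposition \ref{pr2}}

Put $\overline G=G/Z$, so that $L\leq\overline G\leq Aut(L)$. Let $L$ be defined over $\mathbb F_q$, where $q=p^f$.

\begin{lem}
We have $\overline G=L$.
\end{lem}
\begin{proof}
In case (II) this follows from Lemma \ref{sep}, so let $L$ be in the table of Lemma \ref{exist}. Put $G_0=\overline G\cap Inndiag(L)$. The $G_0$-class of a regular unipotent element has size divisible by $|G_0|_{p'}$. This size divides $|S|=|L|$, so $G_0=L$. Thus $\overline G/L$ embeds in $\Gamma=Aut(L)/Inndiag(L)$.

Suppose that $C_L(U_i)$ is abelian, and write $\pi_i=R_e(q)$. Choose $r\in R_{ef}(p)\subseteq\pi_i$ and $u\in L$ of order $r$. Then $|u^L|$ is maximal in $N(G)$ by Lemma \ref{exist}, so $\overline G$ fixes the class $u^L$. Diagonal automorphisms fix the classes of elements of order $r$, and the standard field automorphism $\sigma$ acts on them as the $p$-th power map. Moreover, $u^j\in u^L$ exactly when $j$ lies in the subgroup of order $w_i$ of $(\mathbb Z/r)^\times$. As $p$ has order $ef$ modulo $r$, the power $\sigma^j$ fixes $u^L$ exactly when $ef/w_i$ divides $j$.

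For $B_n$, $C_n$ and $E_7$, the group $\Gamma=\langle\sigma\rangle$ has order $f$, and $e=w_1$ for $i=1$. For $D_n^-$ and $L_n^-$, the group $\Gamma=\langle\sigma\rangle$ has order $2f$. Here $e=2w_i$ if we take $i=1$ for $D_n^-$, and the index with $w_i$ odd for $L_n^-$. In all these cases $\overline G=L$.

For $L_n$, and for $D_n^+$ with $n$ odd, we have $\Gamma=\langle\sigma\rangle\times\langle\tau\rangle$, where the graph automorphism $\tau$ inverts semisimple classes. Here $e=w_i$ for both indices. One of the $w_i$ is even and the other is odd, and $\tau$ fixes $u^L$ exactly when $w_i$ is even. The even index gives $\overline G/L\leq\langle\tau\rangle$, and the odd one then gives $\overline G=L$.

For $D_n^+$ with $n$ even, we have $\Gamma=\langle\sigma\rangle\times\Delta$, where $\Delta$ is the group of standard graph automorphisms. An element of prime order in $\Delta$ centralizes a subgroup $B_{n-1}(q)$, or a subgroup $G_2(q)$ when $n=4$. The order of this subgroup is divisible by $k_1k_2$. So $\Delta$ fixes $u^L$, and $i=2$ shows that the image of $\overline G$ in $\Gamma$ lies in $\Delta$. The preimage of $\Delta$ in $Out(L)$ is $\Delta$ for even $q$. For odd $q$ it is dihedral of order $8$ or is $Sym_4$, and the diagonal automorphisms form a normal four-group. Every non-diagonal element of prime order in it is conjugate into $\Delta$. So if $\overline G\neq L$, then $\overline G$ contains a conjugate of an element of prime order in $\Delta$. This contradicts Lemmas \ref{cent}(iv) and \ref{sep}.
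\end{proof}

Now $G=G'Z$, the group $G'$ is quasisimple, and $N(G')=N(S)$. As $L$ is large, $G'=\widetilde L/D_0$, where $\widetilde L$ is the simply connected version of $L$ and $D_0$ is a subgroup of $D=Z(\widetilde L)$.

If $L\not\simeq S$, then $\{L,S\}=\{B_n(q),C_n(q)\}$ with $q$ odd and $n\geq3$. In these groups and their covers, a noncentral element of $p'$-class size is a long root element times a central element. Its class size is $(q^{2n}-1)/2$ in type $C_n$ and $(q^{2n}-1)(q^{2n-2}-1)/(q^2-1)$ in type $B_n$. These numbers differ, so $L\simeq S$.

It remains to show that $D_0=D$. Assume that $d=|D|>1$. Call a semisimple element $x\in\widetilde L$ regular if its centralizer in the algebraic group is a torus. For such $x$ put
\[
T_x=C_{\widetilde L}(x),\qquad D(x)=\{z\in D: xz\in x^{\widetilde L}\}.
\]
The order of $T_x$ is the value at $q$ of the order polynomial of the torus. This polynomial is a product of cyclotomic polynomials, and its degree is the rank.

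\begin{lem}\label{special}
There is a regular semisimple element $x\in\widetilde L$ with $D(x)=D$, which has the following further properties. If $L=L_n^\varepsilon(q)$, then $(q-\varepsilon)|T_x|=(q^b-\varepsilon^b)^{n/b}$ for a divisor $b\geq n/d$ of $n$. If $L$ is symplectic or orthogonal and $q=3$, then $\Phi_1$ does not divide the order polynomial of $T_x$.
\end{lem}
\begin{proof}
\emph{Linear and unitary groups.} Let $m=n/d$, and let $\zeta\in\overline{\mathbb F}_q$ have order $(q^m-\varepsilon^m)/(q-\varepsilon)$. Since $q$ or $m$ is large, the orbit $\mathcal O$ of $\zeta$ under $\xi\mapsto\xi^{\varepsilon q}$ has length $m$. Its product is $1$. The set $\{\xi:(-1)^{d-1}\xi^d\in\mathcal O\}$ has $n$ elements and product $1$. It is invariant under the same map and under multiplication by $d$-th roots of unity. So it is the spectrum of a regular element $x$ with $D(x)=D$. The $d$-th roots of unity permute the orbits on this spectrum transitively, so the orbits have a common length $b\geq m$.

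\emph{Symplectic and orthogonal groups.} Here $q$ is odd. Let $y_j$ be an irreducible isometry of order $q^j+1$ of a $2j$-dimensional symplectic space, or of an orthogonal space of minus type. In the orthogonal case $y_j$ has determinant $1$ and nontrivial spinor norm. If $q^j>3$, then $y_j$ and $-y_j$ have no common eigenvalue, so $y_j^2$ is also irreducible. Let $\iota$ be an isometry of a plane with eigenvalues $\pm\sqrt{-1}$; for $q=3$ it is $y_1$.

For $C_n$ put $j=\lfloor n/2\rfloor$ and take $x=y_j\oplus(-y_j)$, with an extra summand $\iota$ if $n$ is odd.

In the orthogonal cases we describe the image $x'\in\Omega$ of $x$. It will have both eigenvalues $1$ and $-1$, with multiplicity at most $2$, and all other eigenvalues will be simple. Then $x$ is regular. The centralizer of $x'$ in the algebraic group $SO$ is disconnected, so $D(x)$ contains the kernel of $\widetilde L\to\Omega$. This suffices when $d=2$. When $d=4$ we also make the spectrum invariant under negation. Then $x'$ is conjugate to $-x'$ in $SO$, and again $D(x)=D$. Below, $E_+$ and $E_-$ are nondegenerate planes.

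Let $d=2$, and take both planes of minus type. For $B_n$, $D_n^-$ and $D_n^+$ use, respectively,
\[
1\oplus(-1)_{E_-}\oplus y_{n-1}^\kappa,\qquad
1_{E_+}\oplus(-1)_{E_-}\oplus y_{n-2}^\kappa,\qquad
1_{E_+}\oplus(-1)_{E_-}\oplus y_1\oplus y_{n-3}^\kappa,
\]
with $\kappa\in\{1,2\}$ chosen to make the spinor norm trivial. In the last case $n\geq5$, because $d=2$.

Let $d=4$, so that $L=D_n^\varepsilon(q)$ and $q^n\equiv\varepsilon\pmod4$. Put $j=\lfloor n/2\rfloor-1$ and $y=y_j$. Take $x'=1_{E_+}\oplus(-1)_{E_-}\oplus y\oplus(-y)$, with an extra summand $\iota$ if $n$ is odd. The spinor norm of $-1$ on a space is the discriminant of that space. So we can choose the type of $E_-$ to get $x'\in\Omega$, and then the type of $E_+$ to get total type $\varepsilon$. If $q=3$, then $j$ is large. Replacing $y$ by $y_2\oplus y_{j-2}$ changes the spinor norm of $y\oplus(-y)$, so we can arrange that $E_-$ has minus type. Since $\varepsilon=(-1)^n$, the plane $E_+$ then has minus type too.

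In all these constructions with $q=3$, the order polynomial is a product of polynomials $X^j+1$, as required.

\emph{The groups $E_6^\pm(q)$ and $E_7(q)$.} Here $q$ is large. There is a Frobenius-stable standard Levi subgroup $\mathbf M$ whose derived group is $SL_3^2$, respectively $SL_2^3$, and contains $D$. In Bourbaki's numbering it has nodes $1,3,5,6$, respectively $2,5,7$. Choose a rational element $x_0$ of this derived group with eigenvalues the three cube roots of unity, respectively $\pm\sqrt{-1}$, in each factor. Then $x_0$ is regular in $\mathbf M$ and is $\mathbf M$-conjugate to $x_0z$ for all $z\in D$. The same holds for $x=x_0y$, where $y$ is any rational element of $Z(\mathbf M)^\circ$. Each root outside $\mathbf M$ is nontrivial on $Z(\mathbf M)^\circ$, so it takes the value $1$ at $x$ for a proportion $O(1/q)$ of the elements $y$. Hence some $x$ is regular.
\end{proof}

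Suppose that $D_0\neq D$, and take $x$ as in Lemma \ref{special}. Its image in $S$ has class size $|\widetilde L|/(d|T_x|)$, which is divisible by $|S|_p$. An element of $G'$ with this class size has a centralizer of order prime to $p$. So it is the image of a regular semisimple element $y$, and its class size is $|\widetilde L|/(|D(y)\cap D_0|\,|T_y|)$. Therefore
\begin{equation}\label{tori}
|T_y|=d'|T_x|,\qquad 1<d',\quad d'\mid d.
\end{equation}

Let $L=L_n^\varepsilon(q)$ with $q\leq3$. Then $d\leq4$, so $b\geq n/4$ is large. Write $(q-\varepsilon)|T_y|=\prod(q^{n_j}-\varepsilon^{n_j})$ with $\sum n_j=n$. Comparing the $r$-parts in \eqref{tori} for a prime $r\in R_b(\varepsilon q)$, we see that $n/b$ of the $n_j$ are divisible by $b$. So all of them equal $b$, and $|T_y|=|T_x|$, a contradiction.

In the other cases $q>2$. The quotient of the order polynomials gives $d'=\prod\Phi_i(q)^{g_i}$ with $\sum g_i\varphi(i)=0$. Every prime divisor of $d$ divides $q^2-1$. By Lemma \ref{zs}, the largest $i$ with $g_i\neq0$ is at most $2$. Thus $d'=((q+1)/(q-1))^{g_2}$, which forces $q=3$ and $g_1=-g_2<0$. Then $L$ is symplectic or orthogonal and $\Phi_1$ divides the order polynomial of $T_x$, contrary to Lemma \ref{special}.

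Hence $G'\simeq S$ and $G=G'\times Z$. This proves Proposition \ref{pr2}.

\section{Proof of Proposition \ref{pr3}}

Let $\Omega$ be the set of primes in $(n/2,n]$, and let $p$ be the largest of them. The prime number theorem with its classical error term gives $|\Omega|\sim n/(2\log n)$ and $n-p=o(n/\log^2n)$. For $x\in G$ put $\Pi(x)=\{r\in\Omega: r\nmid|x^G|\}$.

A prime $r\in\Omega$ divides the order of the centralizer of a permutation exactly when the permutation has an $r$-cycle or at least $r$ fixed points. This has two consequences.
\begin{enumerate}
\item[(A)] If $|\Pi(x)|\geq2$ and $r\in\Pi(x)$, then $|x^G|$ divides $n!/r!$. In particular, $\Pi(x)$ contains every prime of $\Omega$ below $r$.
\item[(B)] If $r\in\Omega$ and $r\leq n-3$, then $\Pi(x)=\Omega\cap[1,r]$ for some $x\in G$.
\end{enumerate}

Fix a chief series of $G$. Let $X_1,\dots,X_h$ be its non-abelian factors of order divisible by a prime in $\Omega$. Let $\Omega_i$ be the set of primes in $\Omega$ dividing $|X_i|$.

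\begin{lem}\label{chief}
For $r\in\Omega$, no chief factor of $G$ has order divisible by $r^2$. The $X_i$ are simple, the $\Omega_i$ are disjoint, and no prime in $\Omega$ divides $|Out(X_i)|$.
\end{lem}
\begin{proof}
On an abelian $r$-chief factor $V$, every $g\in G$ satisfies $\dim[V,g]\leq1$. If two elements acting nontrivially had different fixed hyperplanes and different commutator lines, their product would violate this. So all such elements have the same hyperplane, or all have the same line. Irreducibility gives $|V|=r$.

By Lemma \ref{order}, $|X_i|$ divides $n!$, so $X_i$ is simple. Outer automorphism groups of simple groups are solvable. So the last term of the derived series of $G/\bigcap C_G(X_i)$ embeds in $\prod X_i$. It has all the $X_i$ among its composition factors, and therefore equals this product. By Lemma \ref{order} the $\Omega_i$ are disjoint.

The last assertion is clear unless $X_i$ is of Lie type, say of rank $l$ over the field of order $p_0^f$. Comparing $p_0$-parts with $n!$ gives $fl^2=O(n)$. So a prime $r\in\Omega$ dividing $|Out(X_i)|$ would divide $f$. Then $|X_i|$ would have a prime divisor in $R_r(p_0)$, and such a prime is at least $2r+1>n$.
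\end{proof}

For $\Sigma\subseteq\Omega$, call a group $Y$ \emph{$\Sigma$-scattered} if it has a normal series in which the $\Sigma$-part of the order of each factor is $1$ or a prime. The property passes to subgroups of $Y$ and to subsets of $\Sigma$. By Chunikhin's theorem (see \cite{Hall}), a group in which each composition factor has order divisible by at most one prime of $\Sigma$ has Hall $\Sigma$-subgroups, and they are conjugate. A Hall $\Sigma$-subgroup $H$ of $Y$ has an $N_Y(H)$-invariant series with factors of prime order. Hence $N_Y(H)/C_Y(H)$ is solvable. Also $H$ is nilpotent, because $s\nmid r-1$ for $r,s\in\Omega$.

The chain of centralizers in the next proof is an idea of Gorshkov \cite{GorA}.

\begin{lem}
For some $i$ we have $|\Omega_i|\geq|\Omega|/2$.
\end{lem}
\begin{proof}
Let $h\geq2$. We may assume that the least prime $r$ of $\bigcup\Omega_i$ lies in $\Omega_1$. It suffices to show that $\Omega=\Omega_1\cup\Omega_2$. Otherwise take $s\in\Omega_2$ and $t\in\Omega\setminus(\Omega_1\cup\Omega_2)$. Then $G$ is $\{s,t\}$-scattered, and a Hall $\{s,t\}$-subgroup $H$ lies in $C_G(X_1)$. So $G=C_G(X_1)N_G(H)$. As $N_G(H)/C_G(H)$ is solvable, $C_G(H)$ induces all inner automorphisms of $X_1$. Hence some $x\in C_G(H)$ has class size divisible by $r$. But $s,t\in\Pi(x)$ and $r<s$, contrary to (A).

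Let $h\leq1$, with $\Omega_1=\varnothing$ if $h=0$. Then $G$ is $\Sigma$-scattered for
\[
\Sigma=(\Omega\setminus\Omega_1)\cup\{p\}=\{r_1<\dots<r_\nu\}.
\]
Let $P_1\times\dots\times P_\nu$ be a Hall $\Sigma$-subgroup, where $P_j\in Syl_{r_j}(G)$. For $j\leq\nu-3$ choose $x_j$ with $\Pi(x_j)=\Omega\cap[1,r_j]$, using (B). The group $C_G(x_j)$ contains a Hall $\{r_1,\dots,r_j\}$-subgroup of $G$, so we may assume that $x_j$ centralizes $P_1\cdots P_j$. It fails to centralize some $u_{j+1}\in P_{j+1}$. By Lemma \ref{basic}(ii), the centralizers of
\[
1,\quad u_2,\quad u_2u_3,\quad\dots,\quad u_2\cdots u_{\nu-2}
\]
form a strictly decreasing chain. The last element centralizes $P_{\nu-1}P_\nu$, so its class size divides $n!/p!$ by (A). Hence $2^{\nu-3}\leq n^{n-p}$, and $\nu=o(|\Omega|)$.
\end{proof}

Fix such a factor $X=X_i$, and put $M=C_G(X)$.

\begin{lem}
We have $X\simeq Alt_m$ with $0.7n\leq m\leq n$.
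\end{lem}
\begin{proof}
By the prime number theorem it suffices to exclude groups of Lie type. Let $X$ have rank $l$ over $\mathbb F_q$, where $q=p_0^f$. Then $p_0\leq n$ and $fl^2=O(n)$.

The set $\Omega\cap R_b(p_0)$ has at most $\min(n/b,2b)$ elements, since they are $1$ modulo $b$ and their product divides $p_0^b-1$. Summing over the divisors $b$ of $a$, we see that for $a=O(n)$ the number $p_0^a-1$ has at most $n^{1/2+o(1)}$ prime divisors in $\Omega$. The order formula now shows that $l$ is large. So $X$ is classical and $p_0\notin\Omega$.

Partition $\Omega_i$ according to the multiplicative order of $q$. There are $O(\sqrt n)$ parts. Discard the parts with fewer than three elements. The set $\Theta$ of remaining primes has size at least $|\Omega|/3$. Let $t=\max\Theta$, and let $r,s$ be two other primes in its part. Then $X$ has a cyclic subgroup of order $rst$. Regard it as a subgroup of $G/M$. Its preimage in $G$ is $\{r,s,t\}$-scattered, and so contains a nilpotent Hall $\{r,s,t\}$-subgroup of $G$. Choose an $r$-element $u\notin M$ in this Hall subgroup. Then $s,t\in\Pi(u)$, so $\Theta\subseteq\Pi(u)$ by (A). Thus every prime in $\Theta$ divides $|C_X(u)|$.

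Lift the elements of $X$ with order in $\Omega$ to elements of the same order acting on the natural module. The corresponding Sylow subgroups have prime order. Hence the commutator space of such an element has at least half the total dimension, and it is irreducible or the sum of two dual irreducible totally singular subspaces. For two commuting elements of this kind, the commutator spaces are therefore equal or complementary, and so have the same dimension. It follows that every prime in $\Theta$ divides $q^{2e}-1$, where $e$ is this dimension for the image of $u$. So $|\Theta|\leq n^{1/2+o(1)}$, a contradiction.
\end{proof}

In the next lemma we use Lemma \ref{ft}(ii) much as in \cite{GV}.

\begin{lem}
The group $G$ has a normal quasisimple subgroup $E$ with $E/Z(E)\simeq Alt_m$, $[E,M]=1$ and $|G:EM|\leq2$.
\end{lem}
\begin{proof}
Let $V$ be a chief factor of $G$ below $M$, and suppose that $C_G(V)\leq M$. If $V$ is a product of $j$ non-abelian simple groups, then $Alt_m$ is a section of $Sym_j$. So $|V|_2\geq4^m>2^n$, contrary to Lemma \ref{order}.

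Let $V$ be a $t$-group. The group $Alt_m$ is generated by a cycle of length $m$ or $m-1$ and its product with a suitable $3$-cycle. Both have at most four cycles, so their centralizers have order at most $24m^4$. Let $x_1,x_2$ be their preimages in $G$, and put $Y=\langle x_1,x_2\rangle$. Lemma \ref{basic}(i) gives
\[
\dim[V,x_j]\leq\log_t\bigl((n!/m!)_t\bigr)+O(\log n)\leq n-m+O(\log n).
\]
So $\dim[V,Y]\leq0.6n+O(\log n)<m-2$. The kernel of the action of $Y$ on $[V,Y]$ induces a $t$-group on $V$. Hence $Alt_m$ is a section of $GL([V,Y])$, contrary to Lemma \ref{ft}.

Thus $C_G(V)\not\leq M$ for every such $V$. Since $G/M$ is almost simple, the commutator of two normal subgroups not contained in $M$ is not contained in $M$. Let $E$ be minimal among these normal subgroups. Then $E$ is perfect and centralizes every $V$. A perfect group stabilizing a normal series acts trivially, so $[E,M]=1$. The remaining assertions follow from $EM/M\simeq Alt_m$.
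\end{proof}

We have $|Z(E)|\leq2$. The two smallest nontrivial classes of $Alt_n$ consist of the $3$-cycles and the double transpositions. Their sizes are
\[
\alpha=n(n-1)(n-2)/3,\qquad\beta=n(n-1)(n-2)(n-3)/8.
\]
An element of order $3$ in $E$ lying over a $3$-cycle has $m(m-1)(m-2)/3$ conjugates in $G$. Hence $m=n$.

Now $EM/Z(E)\simeq Alt_n\times M/Z(E)$, and the class sizes of this group divide $|Alt_n|$. By Lemma \ref{lcm}, $M/Z(E)$ is abelian. So every element of $M$ has at most four conjugates in $G$, and $M=Z$. In particular $G'=E$.

If $G/Z\simeq Sym_n$, then a preimage of a transposition has at most $n(n-1)<\alpha$ conjugates, which is impossible. So $G=EZ$. If $Z(E)\neq1$, then the two preimages of a double transposition are conjugate in $E$, and $\beta\notin N(G)$. Therefore $G\simeq Alt_n\times Z$.

This completes the proofs of Proposition \ref{pr3} and of the Theorem.

\end{document}
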